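\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Ancient Yamabe flows with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete, conformally flat ancient Yamabe flows with bounded non-negative Ricci curvature in every dimension $n\ge3$. Apart from flat space and shrinking spheres, they are rotationally symmetric and are parametrized by the distributions $\mu$ on $\RR$ with
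\[
\xi^2\mu\ge0\qquad\text{and}\qquad \supp(\mu)\subseteq[-\Gamma,\Gamma],\qquad \Gamma=\min\big\{1,\tfrac12\sqrt{n-2}\big\}.
\]
We determine from $\mu$ which flows are compact and which are of Type I. In particular, there are compact Type II flows with positive sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Yamabe flow
\begin{equation}\label{YF}
\partial_tg=-Rg\qquad\text{on }M\times(-\infty,T)
\end{equation}
in dimensions $n\ge3$. Here $R$ is the scalar curvature divided by $(n-1)(n-2)$, a normalization that only changes the unit of time. Solutions that exist for all large negative times are called ancient. They are the possible models of singularities, and our aim is to list all of them in the following class.

\begin{defn}
Let $g$ be a smooth solution of \eqref{YF}.
\begin{enumerate}[(i)]
\item $g$ is \emph{admissible} if $M$ is a connected open subset of $S^n$, each $g(t)$ is complete, conformal to the round metric and has non-negative Ricci curvature, and the curvature is bounded on compact time intervals.
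\item $g$ is of \emph{Type I} if $\limsup_{t\to-\infty}|t|\sup_MR(\cdot,t)<\infty$, and of \emph{Type II} otherwise.
\end{enumerate}
\end{defn}

\textit{Remarks.} 1. The universal cover of a complete locally conformally flat manifold with non-negative Ricci curvature is conformal to $S^n$, $\RR^n$ or $\RR\times S^{n-1}$ \cite{Zhu}. So, up to coverings, the requirement $M\subseteq S^n$ amounts to local conformal flatness.
\smallskip

2. We do not distinguish between flows that agree for all large negative times.
\smallskip

On surfaces the Yamabe flow is the Ricci flow. There Daskalopoulos, Hamilton and Sesum \cite{DHS} proved that the only ancient flows on $S^2$ are the shrinking spheres and the King--Rosenau solutions. For $n\ge3$ there are more examples. King's explicit solutions persist \cite{King}. There are steady solitons and a one-parameter family of shrinking solitons, which were classified by Daskalopoulos and Sesum \cite{DS} (see also \cite{CSZ,DKS}). Daskalopoulos, del Pino, King and Sesum \cite{DPKS1,DPKS2} merged two shrinking solitons into four- and five-parameter families of compact Type I flows. Compact Type II flows were constructed in \cite{DPS}, but their curvature changes sign. We know of no classification for $n\ge3$ that goes beyond solitons, even under rotational symmetry.

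We will need the following results of Chow \cite{Chow}. The first is the integrated form of his Harnack inequality, which was extended to complete manifolds by Chen and Zhu \cite{CZ}.

\begin{thm}[\cite{Chow,CZ}]\label{T.Chow}
\begin{enumerate}[(i)]
\item For an admissible flow, $p_1,p_2\in M$ and $t_1<t_2$,
\[
R(p_1,t_1)\le R(p_2,t_2)\exp\big(C_n\,d_{g(t_1)}(p_1,p_2)^2/(t_2-t_1)\big).
\]
\item The Yamabe flow of a conformally flat metric on $S^n$ with positive Ricci curvature keeps positive Ricci curvature and shrinks to a point in finite time.
\end{enumerate}
\end{thm}

Our approach comes from the Fisher--KPP equation. Hamel and Nadirashvili \cite{HN} constructed entire solutions of that equation from measures, and their conjecture on the set of all entire solutions was recently proved by Guo, Wang and Zhou \cite{GWZ}. The analogy with merging KPP fronts already guided \cite{DPKS1,DPKS2}. Zlato\v s \cite{Z} trapped an entire solution between two functions of a Laplace transform $\int e^{-\xi\cdot x+(1+|\xi|^2)t}d\mu(\xi)$. Alwan, Han, Lin, Tao and Zlato\v s \cite{AHLTZ} then read off the shape of the solution from the position of $\supp(\mu)$ and of its convex hull relative to the origin. We carry this idea over to \eqref{YF}. The shrinking cylinder is the unstable state, the caps are the fronts, and Type I takes the place of bounded width.

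Let $\ka:=\frac{n-2}4$ and $\Gamma:=\min\{1,\sqrt\ka\}$. With $x:=-2\sqrt\ka\log|z|$, a rotationally symmetric conformal metric on $\RR^n\setminus\{0\}$ has the form
\begin{equation}\label{metric}
g=U|z|^{-2}|dz|^2=U(x,t)\Big(\frac{dx^2}{n-2}+g_{S^{n-1}}\Big),
\end{equation}
and \eqref{YF} becomes
\begin{equation}\label{Ueq}
U_t=-RU=-(1+q_x-\ka q^2),\qquad q:=-(\log U)_x .
\end{equation}
The radial and spherical sectional curvatures are $2\ka q_x/U$ and $(1-\ka q^2)/U$. They are non-negative when
\begin{equation}\label{pos}
q_x\ge0\qquad\text{and}\qquad\ka q^2\le1.
\end{equation}
Let $\cC$ be the set of smooth ancient solutions $U>0$ of \eqref{Ueq} and \eqref{pos} such that $q(\cdot,t_k)\to0$ locally uniformly along some sequence $t_k\to-\infty$.

For $t<0$ we write $S:=\log|t|$ and $\tau:=-S$. We measure the deviation from the cylinder $U=|t|$ by
\begin{equation}\label{ZwD}
Z:=\log\frac{|t|}U,\qquad w:=\frac{1-e^{-(\ka+1)Z}}{\ka+1},\qquad D:=\cL^{-1}w=\frac{e^{-\sqrt\ka|\cdot|}}{2\sqrt\ka}*w,
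\end{equation}
where $\cL:=\ka-\partial_x^2$. To first order, all three functions solve
\begin{equation}\label{lin}
H_\tau=H_{xx}+H,
\end{equation}
which has the solutions $e_\xi(x,\tau):=e^{\xi x+(1+\xi^2)\tau}$. The \emph{trace} of $U$ is the distribution
\begin{equation}\label{trace}
\mu(\phi):=\lim_{S\to\infty}\sqrt{S/\pi}\int_{-1}^1D(2S\xi,-S)\,e^{(1-\xi^2)S}\,(1-\xi^2)\phi(\xi)\,d\xi,\qquad\phi\in C^\infty(\RR).
\end{equation}
If $D$ is replaced by $e_\eta$ with $|\eta|<1$, this limit is $(1-\eta^2)\phi(\eta)$.

Finally, let $\cM$ be the set of real distributions $\mu$ supported in $[-\Gamma,\Gamma]$ for which $\nu:=\xi^2\mu$ is a non-negative measure. Equivalently,
\begin{equation}\label{LK}
\mu(\phi)=\alpha\phi(0)+\beta\phi'(0)+\int_{[-\Gamma,\Gamma]}\frac{\phi(\xi)-\phi(0)-\xi\phi'(0)}{\xi^2}\,d\nu(\xi)
\end{equation}
with arbitrary $\alpha,\beta\in\RR$ and an arbitrary finite measure $\nu\ge0$. Our main result is the following.

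\begin{thm}\label{T.main}
Let $n\ge3$.
\begin{enumerate}[(i)]
\item An admissible flow is static and flat, or is a shrinking round sphere, or is brought by a M\"obius transformation to the form \eqref{metric} with $U\in\cC$.
\item Each $U\in\cC$ has a trace, and the trace is a bijection from $\cC$ onto $\cM$.
\item The solution $U_\mu$ with trace $\mu\in\cM$ extends to an admissible flow. Moreover:
\begin{enumerate}[(a)]
\item If $\xi\mu=0$, then this flow is a shrinking cylinder.
\item If $\xi\mu$ or $-\xi\mu$ is a non-zero non-negative measure, then $M=\RR^n$, and the flow is of Type I if and only if $\supp(\mu)\ne\{0\}$.
\item In all other cases $M=S^n$, and the flow is of Type I if and only if $0$ lies in the interior of the convex hull of $\supp(\mu)$.
\end{enumerate}
\end{enumerate}
\end{thm}

\textit{Remarks.} 1. We will see that the symmetries of \eqref{Ueq} act on traces by
\begin{equation}\label{sym}
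Z_\mu(x+a,\tau+b)=Z_{e^{a\xi+b(1+\xi^2)}\mu}(x,\tau),\qquad U_\mu(x,t+b)=U_{\mu+(b/\ka)\delta_0}(x,t).
\end{equation}
So a Dirac mass at $\xi\ne0$ gives a shrinking soliton, along which $Z$ travels with speed $|\xi|+|\xi|^{-1}$. The change in the minimal speed at $n=6$ is known for solitons \cite{DKS}. The flows in (b) with $\supp(\mu)=\{0\}$ are the steady solitons, which are therefore the only non-compact admissible flows of Type II.
\smallskip

2. The flows in (b) and (c) have positive sectional curvature (see Lemma \ref{L.basic}). In particular, $\mu=\delta_0''$ gives a compact Type II flow with positive sectional curvature.
\smallskip

3. The condition in (c) is the one-dimensional case of hypothesis (H3) in \cite{AHLTZ}. Distributions appear in place of measures because $Z$ may change sign. A L\'evy--Khintchine formula like \eqref{LK} also parametrizes the eternal solutions of a coagulation equation \cite{Ber}.
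\smallskip

4. We borrow the method of moving spheres, used for the Yamabe flow by Ye \cite{Ye}, and the Appell transform \cite{W}. We also use the comparison of critical KPP fronts with a linear Dirichlet problem in a moving domain \cite{Bra,HNRR}.
\smallskip

The theorem says nothing about flows that are not locally conformally flat, or whose Ricci curvature changes sign. The bound on the curvature is used only in part (i).

Sections 2--4 contain the proofs of the three parts of Theorem \ref{T.main}. Some elementary facts about \eqref{Ueq} are collected in the Appendix.

\section{Proof of Theorem \ref{T.main}(i)}

We have $R_t=\frac1{n-2}\Delta R+R^2$. If $R$ vanishes somewhere, the maximum principle gives $R\equiv0$, and the flow is static and flat. So assume $R>0$. In Euclidean coordinates, $g=v^{4/(n-2)}|dz|^2$ with
\begin{equation}\label{FDE}
\partial_t\big(v^{\frac{n+2}{n-2}}\big)=c_n\Delta v\le0 .
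\end{equation}

The Schouten tensor $A$ is a Codazzi tensor with $\tr A=\frac{n-2}2R$. By Simons' identity,
\[
\partial_tA=\tfrac12\nabla^2R=\tfrac1{n-2}\big(\Delta A+|A|^2g-nA^2\big).
\]
Hence the endomorphism $\hat A:=A/\tr A$ solves
\[
\partial_t\hat A=\tfrac1{n-2}\big(\Delta\hat A+2\nabla_{\nabla\log R}\hat A\big)+\tfrac R2\big(|\hat A|^2I-n\hat A^2\big).
\]
If $a$ is its lowest eigenvalue, the Cauchy--Schwarz inequality gives
\[
(n-1)(|\hat A|^2-na^2)\ge(1-na)(1+(n-2)a).
\]
Let $\theta:=\frac{n(1+(n-2)a)}{2(n-1)}\in[0,1]$, which is the lowest Ricci eigenvalue divided by the mean one. We obtain, in the viscosity sense, the Fisher--KPP inequality
\begin{equation}\label{thetaKPP}
\theta_t\ge\tfrac1{n-2}\big(\Delta\theta+2\langle\nabla\log R,\nabla\theta\rangle\big)+R\,\theta(1-\theta).
\end{equation}

We will twice use the following subsolutions. The function $\chi(x):=\cos^2(x/4)$ on $|x|\le2\pi$ satisfies $\chi''+\frac12\chi\ge\frac18$ and $|\chi'|\le\frac14$. So the \emph{bump} $f=m(\tau)\chi(x-X(\tau))$ satisfies
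\begin{equation}\label{bump}
f_\tau\le b\big(f_{xx}-\tfrac14|f_x|+\tfrac12f\big)-\tfrac{b_0m}{80}\qquad\text{if }b\ge b_0>0\text{ and }\Big|\frac{m'}m\Big|+|X'|\le\frac{b_0}{20}.
\end{equation}

\subsection{Proof that the flow emerges from a cylinder}

\begin{lem}\label{L.scale}
Suppose $R(p,t_0)=1$. Then there are conformal Euclidean coordinates centered at $p$ in which $\|\log v\|_{C^k(B_r\times[t_0-r^2,t_0])}\le C_k$ for all $k$. Here $r>0$ and $C_k$ depend only on $n$ and $k$.
\end{lem}

\begin{proof}
Let $K$ be large, then let $\delta$ be small, and put $t_1:=t_0-\delta$. By Theorem \ref{T.Chow}(i) and the sign of the Ricci curvature, $|A|\le CR\le Ce^{CK^2}$ on the $g(t_1)$-ball of radius $K\sqrt\delta$ around $p$. Rescale so that this radius is $1$. Then $t_0-t_1=K^{-2}$, and $|A|$ is as small as we like on the ball.

Use a M\"obius transformation to write $g(t_1)=\omega^{-2}|dz|^2$ with $p=0$, $\omega(0)=1$ and $\nabla\omega(0)=0$. The Euclidean Hessian of $\omega$ is $\frac{|\nabla\omega|^2}{2\omega}I+\omega A$. Integrating along rays and using completeness, we get $B_{1/4}\subseteq M$ and $\frac12\le\omega\le2$ there.

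For $t\in[t_1,t_0]$ we have $v\le C$ on $B_{1/4}$, since $v_t\le0$. Testing \eqref{FDE} with a cutoff function then gives $\int_{B_{1/16}}v\ge c$ for these $t$, if $K$ is large. As $v$ is superharmonic, $v\ge c$ on $B_{1/16}$. Interior estimates for \eqref{FDE} finish the proof.
\end{proof}

Take points at which $\theta$ approaches its infimum over space and time, and pass to a local limit using Lemma \ref{L.scale}. Then \eqref{thetaKPP} shows that this infimum is $0$ or $1$. In the latter case the curvature is constant, and the flow is a shrinking sphere. From now on, $\inf\theta=0$.

\begin{lem}\label{L.neck}
Let $\theta(p_k,t_k)\to0$ and $R_k:=R(p_k,t_k)$, and fix a unit vector $z_0$. Along a subsequence there are M\"obius transformations $\psi_k$ with $\psi_k(z_0)=p_k$ such that
\[
R_k\,\psi_k^*\,g\big(t_k+(t+1)/R_k\big)\to|t|\,|z|^{-2}|dz|^2
\]
smoothly on compact subsets of $(\RR^n\setminus\{0\})\times(-\infty,-1]$.
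\end{lem}

\begin{proof}
Lemma \ref{L.scale} gives a limit on a small backward parabolic ball. There $\theta\equiv0$ by the strong maximum principle. By Hamilton's strong maximum principle for tensors \cite{Ham}, the kernel of the Ricci tensor is parallel, so the limit is locally a product $\RR\times N$. Conformal flatness forces $N$ to have constant curvature. By Liouville's theorem on conformal maps, a M\"obius transformation takes the limit to the stated cylinder and the base point to $z_0$.

Now apply Lemma \ref{L.scale} at the other points of the region of convergence. This enlarges the region by a definite amount, measured at the scale of the cylinder, and the same argument identifies the limit there. Repeating this exhausts $(\RR^n\setminus\{0\})\times(-\infty,-1]$.
\end{proof}

\begin{lem}\label{L.persist}
There is $\eps_1>0$ such that if $\theta(p,t_0)<\eps_1$, then the lowest Ricci eigenvalue at $(p,t)$ is simple for all $t\le t_0$, and $\lim_{t\to-\infty}\theta(p,t)=0$.
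\end{lem}

\begin{proof}
Let $m(t)$ be the infimum of $\theta(p',t)$ over all $p'$ with $d_{g(t)}(p,p')\le20R(p',t)^{-1/2}$. Suppose $m(t_0)<\eps\le\eps_1$, and pick such a $p'$ with $\theta(p',t_0)<\eps$. Fix a large $\Lambda=\Lambda(n)$.

Use the coordinates of Lemma \ref{L.neck} at $(p',t_0)$. On $\{|x|\le\Lambda,\ -\Lambda\le\tau\le0\}$ the flow is then close to the cylinder, with an error that tends to $0$ with $\eps$. This region contains $p$, since $|x(p)|\le21\sqrt n$. Let $t_1$ be the time that corresponds to $\tau=-\Lambda$. Then $\theta(\cdot,t_1)\ge m(t_1)$ on $\{|x-x(p)|\le2\pi\}$.

On the cylinder and for functions of $(x,\tau)$, inequality \eqref{thetaKPP} reads $\theta_\tau\ge\theta_{xx}+\theta(1-\theta)$. So the bumps \eqref{bump} with $b_0=1$ and small height are subsolutions when $\eps_1$ is small. Start with height $m(t_1)$ and center $x(p)$, and let the bump move to $x=0$ while its height doubles. We obtain $m(t_1)<\eps/2$.

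Iteration gives times $t_j$ with $m(t_j)<2^{-j}\eps_1$. They tend to $-\infty$ because $R(p,\cdot)$ is non-decreasing. On $[t_{j+1},t_j]$ the point $p$ lies in an almost cylindrical region, with an error that is always small and tends to $0$ as $j\to\infty$.
\end{proof}

By Lemma \ref{L.neck}, at some time $t_0$ there is an almost cylindrical M\"obius image $O$ of $\{\frac12<|z|<2\}$ on which $\theta<\eps_1$. The set $O$ is simply connected. So by Lemma \ref{L.persist}, the lowest Ricci eigenspace is spanned by a continuous non-vanishing vector field $V_t$ on $O\times(-\infty,t_0]$. The field $V_{t_0}$ is transversal to each cross-section $\Sigma$ of $O$. By homotopy invariance of the degree, no $V_t|_\Sigma$ extends to a non-vanishing field on either of the two balls in $S^n$ bounded by $\Sigma$.

Fix $p\in O$ and $t_k\to-\infty$, and let $\psi_k$ be given by Lemma \ref{L.neck} with $p_k=p$. We claim that a subsequence of $\psi_k$ converges to a M\"obius transformation. Otherwise there are points $a,b$ such that, along a subsequence, $\psi_k\to a$ locally uniformly off $b$ and $\psi_k^{-1}\to b$ locally uniformly off $a$.

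Suppose $b\notin\{0,\infty\}$. Choose $\Sigma\not\ni a$, and let $B$ be the closed ball bounded by $\Sigma$ that misses $a$. Then $\psi_k^{-1}(B)$ shrinks to a point of the cylinder. So $V_{t_k}|_\Sigma$ extends to $B$ without zeros for large $k$, a contradiction.

Suppose $b=\infty$; the case $b=0$ is symmetric. Then $a=p$, so $\psi_k(\{|z|\le1\})\subseteq O$ for large $k$. The field $V_{t_k}$ has no zero on this ball and is transversal to its boundary, again a contradiction.

This proves the claim. After one M\"obius transformation we thus have $\RR^n\setminus\{0\}\subseteq M$ and
\begin{equation}\label{asycyl}
R_k\,g(t_k)\to|z|^{-2}|dz|^2\qquad\text{in }C^\infty_{\rm loc}(\RR^n\setminus\{0\}).
\end{equation}

\subsection{Proof that the flow is rotationally symmetric}

Let $B=B_r(a)$ with $r<|a|$, and let $v^B$ be the Kelvin transform of $v$ in $\partial B$. It solves \eqref{FDE} in $B$ away from the reflections of $0$ and $\infty$. For $v_\infty:=|z|^{-(n-2)/2}$ and $\zeta:=z-a$ we compute
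\[
r^4\Big(v_\infty^{-\frac4{n-2}}-(v^B_\infty)^{-\frac4{n-2}}\Big)=(r^2-|\zeta|^2)\big(|a|^2(r^2+|\zeta|^2)+2r^2a\cdot\zeta\big).
\]
The last factor is positive on $\bar B$. So $v_\infty^B-v_\infty$ is positive in $B$, has non-zero normal derivative on $\partial B$, and tends to $\infty$ at the two singular points.

By \eqref{asycyl}, for large $k$ we have $v\le v^B$ at time $t_k$ in $B$ outside two small balls around these points. The inequality also holds inside the small balls, by the minimum principle for the positive superharmonic function $v^B$. It persists for $t\ge t_k$ by the comparison principle. The two points play no role here, because $(v-v^B)_+$ is bounded and points have zero capacity.

Hence $v\le v^B$ in $B$ at all times. Take $a=(r+r^{-1})e$ with a unit vector $e$, and let $r\to\infty$. We get $v(z,t)\le v(z-2(z\cdot e)e,t)$ whenever $z\cdot e>0$. As $e$ is arbitrary, $v$ is radial, and $g$ has the form \eqref{metric}.

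The radial Ricci curvature is non-negative, so $q_x\ge0$. If $0\in M$, then $q\to\ka^{-1/2}$ as $x\to\infty$. If $0\notin M$, completeness forces $q\le0$. The other end is symmetric, so \eqref{pos} holds. By \eqref{asycyl}, $U\in\cC$.

\section{Proof of Theorem \ref{T.main}(ii)}

Let $U$ be an ancient solution of \eqref{Ueq} and \eqref{pos}, and put $u:=\ka q^2+2\ka q_x\ge0$. Differentiating \eqref{Ueq} gives
\begin{equation}\label{qeq}
q_\tau=e^Z\big[q_{xx}+(1-2\ka)qq_x+q(1-\ka q^2)\big]=e^Z\big[\tfrac1{2\ka}u_x+q(1-u)\big].
\end{equation}
Since $u_\tau=2\ka(q+\partial_x)q_\tau$ and $Z_x=q$, we find a second equation of KPP type,
\begin{equation}\label{ueq}
u_\tau=e^Z\big[u_{xx}+2(1-\ka)qu_x+(u+3\ka q^2)(1-u)\big].
\end{equation}
Fix $\eps_0\in(0,\frac14)$ so small that $u\le2\eps_0$ implies $|2(1-\ka)q|\le\frac14$. Let $\cF(\tau_*)$ be the set of solutions of \eqref{Ueq} and \eqref{pos} on $\{\tau\le\tau_*\}$ such that
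\[
|Z(0,\tau_*)|+u(0,\tau_*)\le\eps_0 .
\]
By Lemma \ref{L.basic}, this set is compact under locally smooth convergence.

\subsection{Proof that the trace exists}

In this subsection $U\in\cF(\tau_*)$, and all constants depend only on $n$ and $\tau_*$. Estimates are asserted for $S\ge S_1$, where $S_1$ is a large constant of this kind.

\begin{lem}\label{L.crude}
We have $|Z|+|q|+|q_x|\le Ce^{-cS}$ for $|x|\le cS$.
\end{lem}

\begin{proof}
By scaling we may take $\tau_*=0$. Lemma \ref{L.basic}(i) gives $U\le C(e^{|x|/\sqrt\ka}+|t|)$. So $e^Z\ge b_0>0$ for $|x|\le\sqrt\ka S+4\pi$. Let $c_1:=\min\{b_0/100,\sqrt\ka\}$.

Suppose that $|q(x_0,-S_0)|\ge e^{-c_1S_0}$ with $|x_0|\le c_1S_0$ and $S_0$ large. As $q$ is monotone, $u(\cdot,-S_0)\ge\ka e^{-2c_1S_0}$ on a half-line ending at $x_0$. Place below it a bump of half this height, centered at $x_0\pm2\pi$. Let $\log m$ and $X$ move linearly to $\log(2\eps_0)$ and $0$ at $\tau=0$. By \eqref{bump} and \eqref{ueq}, the bump stays below $u$. This contradicts $u(0,0)\le\eps_0$.

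The bound on $q$ is proved. The bound on $q_x$ follows by interpolation with Lemma \ref{L.basic}(ii). Integrating \eqref{Ueq} now gives $U(0,t)=|t|+O(|t|^{1-c})$, and $Z_x=q$ gives the bound on $Z$.
\end{proof}

In particular, $\cF(\tau_*)\subseteq\cC$. Conversely, each $U\in\cC$ has $u(0,t_k)\to0$, so it lies in $\cF(0)$ after a time translation and a scaling. Hence $Z(0,\tau)$ and $u(0,\tau)$ tend to $0$ as $\tau\to-\infty$, and $U\in\cF(\tau_*)$ for all large negative $\tau_*$.

We will use the Appell transform
\[
\tilde F(\xi,\sigma):=\sqrt{\frac S\pi}\,\frac{F(x,\tau)}{E(x,\tau)},\qquad\xi=\frac x{2S},\qquad\sigma=\frac1{4S},\qquad E:=e^{-(1-\xi^2)S}.
\]
It turns $F_\tau=F_{xx}+F-N$ into $\tilde F_\sigma=\tilde F_{\xi\xi}-4S^2\tilde N$. It maps the region $|x|\le2S$, which we call \emph{the cone}, to the strip $|\xi|\le1$. Note that $4S^2d\sigma=d\tau$.

\begin{lem}\label{L.center}
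We have $Z\ge-CS^2e^{-S}(1+|x|)$ for all $x\in\RR$.
\end{lem}

\begin{proof}
Let $f(\xi):=\cos^2(\pi\xi/c)$ on $|\xi|\le c/2$, with $c$ from Lemma \ref{L.crude}. Put $\zeta:=S^{-1/2}E^{-1}f(\xi)$, so that
\[
\zeta_\tau+\zeta_{xx}+\zeta=S^{-1/2}E^{-1}f''(\xi)/4S^2.
\]
Multiply \eqref{ueq} by $\zeta$, drop the term $3\ka q^2(1-u)\ge0$, and integrate by parts. Using Lemma \ref{L.crude} and $f''\ge c-Cf$, we get
\[
\frac d{d\tau}\int u\zeta\,dx\ge\int_{|x|\le cS}uS^{-1/2}E^{-1}\Big(\frac{f''}{4S^2}-Ce^{-cS}\Big)dx\ge-\frac C{S^2}\int u\zeta\,dx .
\]
So $\int u\zeta\,dx\le C$, and therefore $\int_{-1}^1q_x\,dx\le CS^{1/2}e^{-S}$.

Let a bar denote the average against a fixed smooth probability density on $[-1,1]$. By \eqref{qeq} and one integration by parts,
\[
|\bar q_\tau-\bar q|\le CS^{1/2}e^{-S}+Ce^{-cS}|\bar q|.
\]
Gronwall's inequality gives $|q|\le CS^{3/2}e^{-S}$ on $[-1,1]$. Next, \eqref{Ueq} gives $|\bar U_t+1|\le CS^{1/2}/|t|$, so $\bar U=|t|+O(S^{3/2})$. Thus $|Z|+|Z_x|\le CS^{3/2}e^{-S}$ at $x=0$. Since $Z$ is convex in $x$, the lemma follows.
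\end{proof}

Because $U_t\le0$, the lemma shows that $U$ grows more slowly than any exponential in $x$. So $D$ is well defined. Let $\Phi(w):=(1-e^{-\ka Z})/\ka$. This is a convex function of $w$, with $\Phi(0)=0$ and $\Phi'(w)=e^Z$. Equation \eqref{Ueq} reads $w_\tau=(\ka+1)w-\cL\Phi(w)$. Hence
\begin{equation}\label{Deq}
D_\tau=(\ka+1)D-\Phi(\cL D)=D_{xx}+D-N,\qquad0\le N:=\Phi(w)-w\le Cw^2 .
\end{equation}

Lemma \ref{L.center} gives $-C\rho\le w\le1$, where
\[
\rho:=S^2e^{-S}(1+|x|)\exp\big(CS^2e^{-S}|x|\big).
\]
We take $S_1$ so large that the rate in the last exponential is at most $\frac1{40}$. Then $\cL^{-1}\rho\le C\rho$. By convexity of $Z$, we have $w\ge w(x,\tau)$ on a half-line ending at $x$, so $w_+\le2\ka\cL^{-1}w_+$. It follows that
\begin{equation}\label{Dfacts}
-C\rho\le D\le C,\qquad|D_x|\le\sqrt\ka\,D+C\rho,\qquad|w|\le2\ka D+C\rho .
\end{equation}
Let $P:=D+C_1S^3e^{-S}$ with $C_1$ large. For $|x|\le3S$ we then have $0<P\le C$ and
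\begin{equation}\label{Pfacts}
\rho+|D|+|D_x|+|w|\le CP,\qquad P_\tau\ge P_{xx}+\big(1-6S^{-1}-CP\big)P .
\end{equation}
Let $y:=2S-|x|$. In the cone, $E=e^{-y+y^2/4S}$, so $e^{-y}\le E\le e^{-y/2}$.

\begin{lem}\label{L.poly}
There is a constant $k$ such that $P\le CS^kE$ in the cone.
\end{lem}

\begin{proof}
Fix $(x_0,-S_0)$ in the cone with $S_0$ large. Let $S_*:=K\log S_0$, where $K$ will be chosen below, and put $s:=S-S_*$ and $s_0:=S_0-S_*$. If $|x_0|\ge2s_0-2$, then $E(x_0,-S_0)\ge cS_0^{-2K}$, and the bound $P\le C$ suffices.

Otherwise let $\xi_0:=x_0/2s_0$ and $m:=S_0^{-2}e^{-(1-\xi_0^2)s_0}$. Then $m\le S_0^{2K}E(x_0,-S_0)$. Since $|P_x|\le CP$, it is enough to rule out that $P(\cdot,-S_0)\ge m$ on $J:=[x_0-1,x_0+1]$.

Suppose this holds. Let $\ell$ solve \eqref{lin} in $\{|x|<2s,\ 1\le s\le s_0\}$, with zero lateral values and initial value $m1_J$. By comparison,
\[
\ell\le eS_0^{-2}e^{\xi_0x-(1+\xi_0^2)s}\le eS_0^{-2}.
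\]
So $(S/S_0)^6e^{-C'(S_0-S)/S_0^2}\ell$ is a subsolution of the inequality in \eqref{Pfacts} for a suitable $C'$. Hence $P\ge cS_0^{-6}\ell$.

Take the Appell transform with $s$ in place of $S$. Then $e^{\pi^2\sigma/4}\int_{-1}^1\tilde\ell\cos\frac{\pi\xi}2\,d\xi$ is constant in time, and initially it is at least $cS_0^{-7/2}$. Evaluating it at $s=1$ gives
\[
\max_{|x|\le2}P(x,-S_*-1)\ge cS_0^{-10}.
\]
By Lemma \ref{L.crude} and $w\le1$, the left-hand side is at most $Ce^{-cS_*}=CS_0^{-cK}$. This is a contradiction when $K$ is large.
\end{proof}

Next we remove the power of $S$ near the boundary of the cone. Let
\[
\Theta_\eta:=e^{(1+\eta^2)\tau}\cosh\eta x,
\]
and let $G$ be the Dirichlet heat kernel of $(-1,1)$. Comparison with a half-line gives
\begin{equation}\label{G}
G(\xi,\xi',\sigma)\le C(1-\xi)(1-\xi')\,\sigma^{-3/2}e^{-(\xi-\xi')^2/4\sigma}.
\end{equation}

\begin{lem}\label{L.sharp}
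In the cone,
\[
N\le C\big(e^{-1.1y}+e^{-3S/2}\big)\qquad\text{and}\qquad\int_{3/4\le|\xi|\le1}|\tilde D|\,(1-|\xi|)\,d\xi\le C .
\]
\end{lem}

\begin{proof}
By Lemma \ref{L.poly}, there is $\Lambda$ such that $N\le CS^{-4}E^{1.9}$ outside the layer $0\le y\le\Lambda\log S$. Also $E^{1.9}\le e^{-1.1y}$ for $|\xi|\ge\frac14$, and $E^{1.9}\le e^{-3S/2}$ for $|\xi|\le\frac14$. In the layer $E\le Ce^{-y}$, so
\begin{equation}\label{layer}
P\le CS^j(1+y)e^{-y}
\end{equation}
holds there with $j=k$. We show that \eqref{layer} for some $j\ge0$ implies \eqref{layer} for $j':=\max\{j-\frac14,0\}$. By symmetry, we consider only $x>0$.

Choose a smooth $f$ that vanishes on $[-1,\frac12]$, is convex near $\frac12$, is positive on $(\frac12,1)$, and equals $1-\xi$ on $[\frac34,1]$. Then $f''\ge-Cf$. From $N\le CP$ and \eqref{layer} we get
\[
\int\tilde Nf\,d\xi\le CS^{j-3/2}\log^3S.
\]
By \eqref{Dfacts}, $\tilde D\ge-C$ on $[\frac12,1]$. So $I:=\int\tilde Df\,d\xi$ satisfies
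\[
\frac{dI}{d\sigma}=\int\tilde Df''\,d\xi+\tilde D(1,\sigma)-4S^2\int\tilde Nf\,d\xi\ge-CI-C-4S^2\int\tilde Nf\,d\xi .
\]
Integration from $\sigma$ to $1/4S_1$ yields $I\le CS^{j'}$.

For large $C$, the function $D-C\Theta_1$ is a subsolution of \eqref{lin} that is negative on the boundary of the cone. Using \eqref{G}, and Lemma \ref{L.poly} for $\xi'\le\frac34$, we find in the layer
\[
(\tilde D-C\tilde\Theta_1)(\xi,\sigma)\le\int G(\xi,\xi',\tfrac\sigma2)\,\tilde D_+(\xi',\tfrac\sigma2)\,d\xi'\le C(1-\xi)S^{j'+3/2}.
\]
This is \eqref{layer} with $j'$. After finitely many steps we reach $j=0$, and both claims follow.
\end{proof}

\begin{prop}\label{P.trace}
The trace $\mu$ of $U$ exists, belongs to $\cM$, and depends continuously on $U\in\cF(\tau_*)$. Define $H_\mu$ in the cone by $\tilde H_\mu(\xi,\sigma):=\mu(\phi)$ with $\phi(\xi')=G(\xi,\xi',\sigma)/(1-\xi'^2)$. Then
\begin{equation}\label{DH}
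|D-H_\mu|\le C\big(\Theta_1+e^{-3S/2}\big)\qquad\text{in the cone.}
\end{equation}
\end{prop}

\begin{proof}
For smooth $f$ with $f(\pm1)=0$, let $I_f:=\int_{-1}^1\tilde Df\,d\xi$. We have $|\tilde D(\pm1,\sigma)|\le C\sqrt S$, and Lemma \ref{L.sharp} gives $4S^2\int\tilde N|f|\,d\xi\le C_f\sqrt S$. Therefore
\[
\frac{dI_f}{d\sigma}=I_{f''}+O(\sigma^{-1/2}).
\]
Suppose first that $f$ is linear near $\pm1$. Then this identity also applies to $f'',f^{(4)},\dots$. All these integrals are $O(\sigma^{-k-1})$ by Lemma \ref{L.poly}, so repeated integration shows that they are bounded. Hence $I_f$ converges as $\sigma\to0$, uniformly on $\cF(\tau_*)$.

A general $f=(1-\xi^2)\phi$ can be made linear near $\pm1$ by a change that is supported in $|\xi|\ge\frac34$ and bounded by $\eps(1-|\xi|)$. By Lemma \ref{L.sharp}, the limit \eqref{trace} thus exists uniformly on $\cF(\tau_*)$. So it is continuous in $U$, and it is a distribution by the Banach--Steinhaus theorem.

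Since $\tilde D\ge-CS^4e^{-\xi^2S}$, we have $\mu\ge0$ away from $0$. In $(-1,1)$ let $\mu_0:=\lim\tilde D=\mu/(1-\xi^2)$. The identity $\widetilde{F_x}=\xi\tilde F+2\sigma\tilde F_\xi$ shows that $\tilde w\to(\ka-\xi^2)\mu_0$. By Lemma \ref{L.poly}, $\tilde Z$ has the same limit. So $Z_{xx}\ge0$ gives $\xi^2(\ka-\xi^2)\mu_0\ge0$. Hence $\xi^2\mu\ge0$ near $0$ as well.

For $n\ge6$ this proves $\mu\in\cM$. For $n\le5$ we have $\Gamma=\sqrt\ka<1$. Integrating \eqref{Dfacts} in $x$ from $x=2\Gamma S$, where $E=e_\Gamma$, we get
\begin{equation}\label{outer}
\rho+|D|+|w|\le C\,\frac PE(2\Gamma S,\tau)\;e_\Gamma(x,\tau)\qquad\text{for }x\ge2\Gamma S .
\end{equation}
Now $e_\Gamma/E=e^{-(\xi-\Gamma)^2S}$, so $\mu$ vanishes for $\xi>\Gamma$. By symmetry it vanishes for $\xi<-\Gamma$.

It remains to prove \eqref{DH}. Let $H^{\tau_0}$ solve \eqref{lin} in the cone with zero lateral values and $H^{\tau_0}=D$ at time $\tau_0$. The function
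\[
W:=4\Theta_1-e^{2.2\tau}\cosh(1.1x)+e^{3\tau/2}
\]
is positive in the cone and at least $1$ on its boundary. By Lemma \ref{L.sharp}, $W_\tau-W_{xx}-W\ge cN$. Hence $|D-H^{\tau_0}|\le CW$. Finally, $H^{\tau_0}\to H_\mu$ as $\tau_0\to-\infty$, by the representation of $\tilde H^{\tau_0}$ through $G$.
\end{proof}

\subsection{Proof that the trace determines the flow}

Let $U_1,U_2\in\cC$ have the same trace $\mu$, and let $\delta:=D_1-D_2$. Since $w_i=\cL D_i$, it suffices by symmetry to show $\delta\le0$ for $S\ge S_1$. By \eqref{DH},
\begin{equation}\label{d1}
|\delta|\le C\big(\Theta_1+e^{-3S/2}\big)\qquad\text{in the cone.}
\end{equation}
For $n\le5$ the caps lie far outside the cone, and we need a further estimate. Let $\Omega:=e^{3\tau/2}\cosh(x/10)$.

\begin{lem}\label{L.pushed}
If $n\le5$, then $|\delta|\le C(\Theta_\Gamma^{1.1}+\Omega)$ for all $x\in\RR$.
\end{lem}

\begin{proof}
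Away from $0$, $\mu$ is a finite measure on $[-\Gamma,\Gamma]$. So $\tilde H_\mu(\pm\Gamma,\sigma)\le C\sqrt S$, and \eqref{DH} gives $P_i\le CE$ at $|x|=2\Gamma S$. By \eqref{outer},
\[
|D_i|+|w_i|\le C\Theta_\Gamma\qquad\text{for }|x|\ge2\Gamma S.
\]
For $|x|\le2\Gamma S$ we have $\Theta_1\le C\Theta_\Gamma$. Outside the cone, $|D_i|\le C\Theta_1$ by \eqref{Dfacts}. Combine these facts with \eqref{d1}, Lemma \ref{L.sharp}, $-C\rho\le w_i\le1$ and $\rho^2\le C\Omega$. We get, for all $x$,
\[
N_i\le C\big(\Theta_\Gamma^{1.1}+\Omega\big),\qquad|\delta|\le C\big(\sqrt{\Theta_1\Theta_\Gamma}+\Omega\big)\le C\big(e^{-cS}\Theta_{(1+\Gamma)/2}+\Omega\big).
\]
Since $\Gamma^2\le\frac34$, the function $W:=\Theta_\Gamma^{1.1}+\Omega$ satisfies $W_\tau-W_{xx}-W\ge cW$. By \eqref{Deq} and the maximum principle,
\[
|\delta|\le CW+Ce^{-cS_0}\Theta_{(1+\Gamma)/2}\qquad\text{for }S_1\le S\le S_0.
\]
Let $S_0\to\infty$.
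\end{proof}

Now let $n\ge3$ be arbitrary. Put $c_0:=\Gamma+\Gamma^{-1}\le\frac52$, and redefine $y:=c_0S-|x|$. Then $\frac12e^{-\Gamma y}\le\Theta_\Gamma\le e^{-\Gamma y}$. By \eqref{Deq},
\[
\cP\delta:=\delta_\tau+a\cL\delta-(\ka+1)\delta=0,
\]
where $a$ lies between $e^{Z_1}$ and $e^{Z_2}$. Fix a large $L$, and work in $Q:=\{y\ge-L,\ S\ge S_1\}$. Let
\[
\Xi:=\begin{cases}\Theta_\Gamma&\text{if }n\le5,\\ e^{2\tau}\big[(2S+L+2)\cosh x-x\sinh x\big]&\text{if }n\ge6.\end{cases}
\]
For $n\ge6$ we have $\Xi\ge(y+L+2)\Theta_1$ and $\cL\Xi=(\ka-1)\Xi+2\Theta_1$. So in all cases, for $\eps>0$ and a constant $C_2$, the function
\[
W:=\eps(\Xi+e^\tau)+C_2e^{-\Gamma L/2}\Theta_\Gamma
\]
solves \eqref{lin} and satisfies $0\le\cL W\le\ka W$ in $Q$. By Lemma \ref{L.center},
\[
1-a\le\lambda(\tau):=\min\{1,CLS^3e^{-S}\}\qquad\text{in }Q.
\]
Hence $\cP W=(a-1)\cL W\ge-\ka\lambda W$. With $\vartheta(\tau):=\exp(\ka\int_{-\infty}^\tau\lambda)$, we get $\cP(\vartheta W)\ge0$ and $1\le\vartheta\le L^C$.

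Let $F:=\delta-\vartheta W$, so that $\cP F\le0$. On $y=-L$ we have $\delta\le Ce^{L/20}$ by \eqref{Dfacts}. So $F\le0$ there, if $C_2$ is large independently of $L$ and $\eps$. By \eqref{d1} for $n\ge6$ and by Lemma \ref{L.pushed} for $n\le5$, there are $Y$ and $S_2$ such that $F\le0$ for $y\ge Y$ and $S\ge S_2$. We may assume that $S_2>Y$ and that $a\ge\frac12$ in $Q$ for $S\ge S_2$.

There remain the two strips $-L<y<Y$, in which $F$ is bounded. There
\[
e^{\Gamma y}\,\cP\big(e^{-\Gamma y}r(y,\tau)\big)=r_\tau-c_0r_y-a(r_{yy}-2\Gamma r_y)+(a-1)(\ka-\Gamma^2)r .
\]
For $S\ge S_2$ and small $\eta>0$, this is non-negative when
\[
r=\vartheta e^{-\eta\tau}(2e^{10L}-e^{-10y}).
\]
This $r$ tends to $\infty$ uniformly as $\tau\to-\infty$. So $F$ lies below every positive multiple of $e^{-\Gamma y}r$, and $F\le0$ in the strips for $S\ge S_2$.

The maximum principle now gives $F\le0$ in all of $Q$. Letting $\eps\to0$ yields $\delta\le C_2L^Ce^{-\Gamma L/2}\Theta_\Gamma$. Letting $L\to\infty$ yields $\delta\le0$.

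\subsection{Proof that each $\mu\in\cM$ is a trace}

We start with finitely many atoms. As in \cite{Z,AHLTZ}, we trap the solution between two functions of a solution of \eqref{lin}.

\begin{lem}\label{L.atoms}
Let $H=\sum_im_ie_{\xi_i}$ be a finite sum with $m_i>0$ and $0<|\xi_i|<\Gamma$. Then there are $U\in\cC$, $p>1$ and $C$ such that $Z\ge0$ and
\begin{equation}\label{sandwich}
H-CH^p\le D\le H .
\end{equation}
If all $\xi_i$ are positive, then $q\ge0$.
\end{lem}

\begin{proof}
Choose $p\in(1,2]$ with $p\max|\xi_i|<\Gamma$. Since $|H_x|\le H\max|\xi_i|$, we have $\cL^{-1}H^p\le CH^p$ and
\[
(\partial_\tau-\partial_x^2-1)H^p=(p-1)\big(1-pH_x^2/H^2\big)H^p\ge cH^p .
\]
The function $h:=\cL H$ is also a positive sum of exponentials, and it is comparable to $H$. So
\[
Z(\cdot,\tau_0):=\ka^{-1/2}\log\big(1+\ka^{1/2}h(\cdot,\tau_0)\big)
\]
satisfies \eqref{pos}. Evolve it by Lemma \ref{L.cauchy}. By Lemma \ref{L.comp}, $Z$ stays non-negative, and it stays non-decreasing in $x$ if all $\xi_i$ are positive.

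At time $\tau_0$ we have $h-Ch^p\le w\le h$, which gives \eqref{sandwich} at that time. The upper bound persists because $N\ge0$. Then $0\le w\le\min\{1,2\ka H\}$, so $N\le CH^p$. Hence the lower bound persists too, with $C$ independent of $\tau_0$.

The bound $w\le2\ka H$ also keeps $Z(0,\cdot)$ bounded up to a time independent of $\tau_0$. So we can let $\tau_0\to-\infty$ along a subsequence.
\end{proof}

By \eqref{sandwich}, this solution has trace $\sum_im_i(1-\xi_i^2)\delta_{\xi_i}$.

For any $U\in\cC$, the function $D$ of the time translate $U(x,t+b)$ is
\[
\frac{1-\lambda}{\ka(\ka+1)}+\lambda D\big(x,\tau-\log(1-be^\tau)\big),\qquad\lambda:=(1-be^\tau)^{\ka+1}.
\]
In the cone this equals $D+\frac b\ka e^\tau+O(e^\tau S^kE)$, by \eqref{Deq}, \eqref{Pfacts} and Lemma \ref{L.poly}. This proves the second identity in \eqref{sym}.

Call the solutions from Lemma \ref{L.atoms} and their time translates \emph{elementary}. We continue them by Lemma \ref{L.cauchy} until they vanish. For elementary solutions, the first identity in \eqref{sym} follows from \eqref{sandwich} and the last display.

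Each $\mu\in\cM$ is a limit of traces $\mu_j$ of elementary solutions $U_j$. Indeed, approximate $\nu$ in \eqref{LK} weakly by finite sums $\nu_j$ of atoms in $0<|\xi|<\Gamma$, and start from $\xi^{-2}\nu_j$. To change its first moment by $b$, add $(b/\eta)\delta_\eta$, where $\eta$ is tiny and has the sign of $b$. This changes $\nu_j$ only by the mass $b\eta$. Then correct $\alpha$ by a multiple of $\delta_0$.

Let $\tau_j\le0$ be maximal with $U_j\in\cF(\tau)$ for all $\tau\le\tau_j$. Suppose that $\tau_j\to-\infty$ along a subsequence. The shifts $Z_j(x,\tau+\tau_j)$ lie in $\cF(0)$ and satisfy $|Z|+u=\eps_0$ at $(0,0)$. Their traces $e^{(1+\xi^2)\tau_j}\mu_j$ tend to $0$, by \eqref{LK}. A subsequential limit then has trace $0$. By uniqueness and Lemma \ref{L.comp} it is $Z\equiv0$, a contradiction.

So all $U_j$ lie in a single set $\cF(\tau_*)$. By Proposition \ref{P.trace}, every subsequential limit has trace $\mu$. This proves that $U_\mu$ exists, and that $U_j\to U_\mu$ for $\tau\le\tau_*$. Passing to the limit also gives the first identity in \eqref{sym} for all $\mu\in\cM$.

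\section{Proof of Theorem \ref{T.main}(iii)}

Part (a) follows from \eqref{sym}, because $\xi\mu=0$ means that $\mu$ is a multiple of $\delta_0$. Assume now that $\xi\mu\ne0$, and let $U:=U_\mu$. Then $q_x>0$ by Lemma \ref{L.basic}(iii).

\subsection{Proof that the flow lives on $\RR^n$ or $S^n$}

\begin{lem}\label{L.pole}
If $q(x_0,t_0)\ge\eps>0$, then the flow extends smoothly to $z=0$ at and shortly before time $t_0$. Moreover, $R(x,t_0)\le C/U(x_0,t_0)$ for $x\ge x_0$, where $C$ depends only on $n$ and $\eps$.
\end{lem}

\begin{proof}
Normalize so that $x_0=t_0=0$ and $U(0,0)=1$. By Lemma \ref{L.basic} and \eqref{qeq}, there is $\delta>0$ such that $q\ge\eps/2$ and $U\le Ce^{-\eps x/2}$ for $x\ge0$ and $-2\delta\le t\le0$. By \eqref{ueq}, the bounded function $f:=1-u$ solves
\[
Uf_t=f_{xx}+2(1-\ka)qf_x-(u+3\ka q^2)f,
\]
and $u+3\ka q^2\ge\ka\eps^2$ in this region. For small $\eta,c>0$ and any $\ell\ge1$, the function
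\[
\frac{\cosh\eta(x-2\ell)}{\cosh\eta\ell}+\exp\big(-ce^{\eps\ell/2}(t+2\delta)\big)
\]
is a supersolution on $[\ell,3\ell]\times[-2\delta,0]$. Hence $|f|\le Ce^{-cx}$ for $x\ge0$ and $-\delta\le t\le0$.

As $1-\ka q^2=f+2\ka q_x$, we get $\int_0^\infty(\ka^{-1/2}-q)\,dx\le C$. So $|z|^{-2}U=e^{x/\sqrt\ka}U$ lies between two positive constants on $0<|z|\le1$. The singularity of $v$ in \eqref{FDE} at $z=0$ is therefore removable. Interior estimates bound $R$ for $x\ge1$, and Lemma \ref{L.basic} bounds it for $0\le x\le1$.
\end{proof}

Suppose that $q(\cdot,t_0)$ changes sign. Then both ends close up, so $U(\cdot,t_0)$ lies below the factors of all large round spheres. By Lemma \ref{L.comp}, $q$ changes sign at all later times too. Suppose instead that $U(\cdot,t_0)$ is monotone. Comparison with its translates shows that it remains so.

Hence there are two cases. Either $q$ changes sign at all times, and $M=S^n$. Or $q$ has a fixed sign, one end closes up, and the other is complete, so that $M=\RR^n$. At a complete end $U$ is bounded below, and $R\le C/U$. In both cases the flow is admissible.

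We now show that $q\ge0$ if and only if $\xi\mu\ge0$; the opposite sign is symmetric. Let $q\ge0$. Then $D_x\ge0$, so $\xi\mu\ge0$ in $(-1,1)$, as in the proof of Proposition \ref{P.trace}. Near $\xi=1$ we already know that $\mu\ge0$. For $x\le0$ we have $D\le D(0,\tau)\le CS^ke^{-S}$, so $\mu$ vanishes for $\xi<0$. Thus $\xi\mu\ge0$.

Conversely, let $\xi\mu\ge0$. This measure is supported in $[0,\Gamma]$, because $\xi^2\mu\ge0$. Approximating it by atoms in $(0,\Gamma)$ exhibits $U_\mu$ as a limit of elementary solutions with $q\ge0$.

\subsection{Proof of the criterion for Type I}

If the end $x=\infty$ is complete, then $U(x,t)\ge U(0,t)$ for $x\ge0$. So $|t|R$ stays bounded there as $t\to-\infty$. By symmetry, the remaining claims of (b) and (c) follow from the next result.

\begin{prop}
Suppose that the end $x=\infty$ closes up. Then $|t|R$ stays bounded on $\{x\ge0\}$ as $t\to-\infty$ if and only if $\supp(\mu)\cap(0,\Gamma]\ne\emptyset$.
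\end{prop}

\begin{proof}
For large $S$, let $X(\tau)$ be the smallest $x>0$ with $|Z|+u=\eps_0$. The translate of $Z$ that has $(X(\tau),\tau)$ as its origin lies in $\cF(0)$. By \eqref{sym}, its trace is
\[
\mu_\tau:=e^{\xi X(\tau)-(1+\xi^2)S}\mu .
\]
Along any sequence $\tau\to-\infty$, a subsequence of these translates converges to some $Z_\infty\not\equiv0$. Its trace is $\mu_\infty=\lim\mu_\tau$, and $\mu_\infty\ne0$ by uniqueness.

Suppose that $\supp(\mu)\subseteq[-\Gamma,0]$. Then \eqref{LK} gives $|\mu_\tau(\phi)|\le C_\phi(X+S)^2e^{-S}$. So $X(\tau)\ge ce^{S/2}$ for large $S$. The function $e^{x/\sqrt\ka}U$ is non-decreasing in $x$, and its limit at $z=0$ has logarithmic time derivative $-R$. If $|t|R$ were bounded at $z=0$, we would get $e^{x/\sqrt\ka}U\le|t|^C$. This means $Z\ge x/\sqrt\ka-CS$, which contradicts $Z(X(\tau),\tau)\le\eps_0$.

Suppose that $\nu([\xi_0,\Gamma])>0$ for some $\xi_0>0$. Since $\mu_\tau(\xi^2)$ is bounded, we have $X(\tau)\le CS$. So each $\mu_\infty$ vanishes on $(-\infty,1/C)$ and is a non-zero non-negative measure on $(0,\Gamma]$. By the previous subsection, $q_\infty>0$. Hence $\liminf_{\tau\to-\infty}q(X(\tau),\tau)>0$, and Lemma \ref{L.pole} bounds $|t|R$ for $x\ge X(\tau)$. For $0\le x\le X(\tau)$ we have $|t|R\le Ce^Z\le C$.
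\end{proof}

\section{Appendix}

Here we prove the elementary facts about \eqref{Ueq} that were used above.

\begin{lem}\label{L.basic}
Let $U$ be an ancient solution of \eqref{Ueq} and \eqref{pos}. Then the following hold, with constants that do not depend on $U$.
\begin{enumerate}[(i)]
\item $U(x,t')\le U(x,t)\le C(U(x,t')+t'-t)$ for $t\le t'$.
\item $|\partial_x^jq|\le C_j$ for all $j$. In particular, $R\le C/U$.
\item If $q_x(x_0,t_0)=0$, then $q\equiv0$ or $\ka q^2\equiv1$ for $t\le t_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $U_t\le0$ and $-\frac d{dt}\int_x^{x+1}U\le1+2\ka^{-1/2}$. Moreover, $\log U$ is Lipschitz in $x$ with constant $\ka^{-1/2}$.

(ii) Scale so that $U(x_0,t_0)=1$. By (i), $\log U$ is bounded on $[x_0-1,x_0+1]\times[t_0-1,t_0]$. It has bounded gradient and solves a uniformly parabolic equation there, so interior estimates apply.

(iii) Differentiating \eqref{qeq} gives a linear parabolic equation for $q_x$ whose source is a positive multiple of $q^2(1-\ka q^2)\ge0$. By the strong maximum principle, both $q_x$ and this source vanish for $t\le t_0$.
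\end{proof}

The next lemma is a form of the $L^1$ contraction for fast diffusion \cite{HP}. It applies to all $U\in\cC$, by Lemma \ref{L.center}.

\begin{lem}\label{L.comp}
Let $U_1,U_2$ solve \eqref{Ueq} and \eqref{pos} for $t>t_0$ and be continuous up to $t_0$. Suppose that at time $t_0$ they grow more slowly than any exponential, and that $U_1\le U_2$. Then $U_1\le U_2$ for as long as both exist.
\end{lem}

\begin{proof}
Equation \eqref{Ueq} reads $(U^{\ka+1})_t=-\frac{\ka+1}\ka\cL(U^\ka)$. The weight $\zeta:=1/\cosh(x/2)$ satisfies $\cL\zeta\ge0$. By Kato's inequality, $\int(U_1^{\ka+1}-U_2^{\ka+1})_+\,\zeta\,dx$ is non-increasing.
\end{proof}

\begin{lem}\label{L.cauchy}
Let $U_0>0$ be smooth and bounded and satisfy \eqref{pos}. Then there is a solution of \eqref{Ueq} and \eqref{pos} on some interval $[t_0,T)$, with $U(\cdot,t_0)=U_0$ and $U\to0$ locally uniformly as $t\to T$.
\end{lem}

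\begin{proof}
The round sphere has $q=\ka^{-1/2}\tanh\frac x{2\sqrt\ka}$. Approximate $-(\log U_0)_x$ locally uniformly by smooth functions with positive derivative that agree with translates of this profile near $\pm\infty$. We obtain metrics of positive curvature on $S^n$ whose factors converge to $U_0$.

By Theorem \ref{T.Chow}(ii), their flows satisfy \eqref{pos} until they vanish. Extend them by zero afterwards. The estimates in the proof of Lemma \ref{L.basic}(i) make them locally equicontinuous, so a subsequence converges. The limit is positive exactly on a time interval $[t_0,T)$, and it is smooth for $t_0<t<T$ by interior estimates. Comparison with a cylinder gives $T<\infty$.
\end{proof}

\end{document}
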